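\documentclass[12pt,leqno]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{\it Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Pj}{\mathbf{P}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\title{Holomorphic Curves off Ample Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\setlength{\baselineskip}{18pt}
\maketitle
\begin{abstract}
We prove that the complement of $2m+1$ ample divisors of a projective
variety, no $m+1$ of which have a common point, is complete hyperbolic and
hyperbolically imbedded.
The number $2m+1$ is optimal, and nothing is assumed about the numerical
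classes of the divisors.
This removes the N\'eron-Severi rank from the hyperbolicity criterion of
Noguchi and Winkelmann, and proves part (b) of Levin's Picard-type conjecture
for ample divisors.
It is deduced from a Second Main Theorem which extends that of Eremenko and
Sodin to divisors in different classes.
We also show that the dimension bound conjectured by Levin is false for nef
and big divisors, both for entire curves and for integral points.
\end{abstract}

\section{Introduction and results.}

A non-constant entire curve in $\Pj^m(\C)$ omits at most $2m$ hyperplanes in
general position (Fujimoto [Fu72], Green [G72]).
Eremenko and Sodin [ES92] obtained the same number for hypersurfaces.
Their proof applies to the hypersurface sections of any one projective
imbedding of a variety (see [E02]).
For ample divisors lying in different numerical classes, the published bounds
involve the rank of these classes or an extra factor of the dimension.
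In this paper we show that the correct number is still $2m$.

Let $X$ be a complex projective variety, possibly singular.
Divisors on $X$ are effective and Cartier unless they are called
$\Q$-divisors, and a divisor and its support are denoted by the same letter.
A family $\{D_i\}_{i=1}^l$ of divisors, with repetitions allowed, is
{\it in $m$-subgeneral position} if no point of $X$ lies on more than $m$ of
its members.
It is {\it in general position} if any $k$ members meet in codimension at
least $k$, the intersection being empty for $k>\dim X$.
General position implies $m$-subgeneral position with $m=\dim X$.

Let the $D_i$ be ample. Let $W\subset X$ be a subvariety which admits a
non-constant holomorphic curve
\begin{equation}
\label{curve}
f:\C\to W\setminus\bigcup_{D_i\not\supset W}D_i
\end{equation}
with Zariski dense image.
For $X$ smooth of dimension $m$ and hypersurfaces $D_i$ in general position,
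Noguchi and Winkelmann [NW02, Theorem 1.1, (ii)] proved
\begin{equation}
\label{NW}
(l-m)\dim W\leqq m\,(\varrho-q(W))^+ .
\end{equation}
Here $\varrho$ is the rank of the group generated by the classes $c_1(D_i)$,
and $q(W)$ is the irregularity of $W$.
Thus no such curve exists if $l>m(\varrho+1)$.
Levin [L09, Conjecture 5.4B] conjectured that the rank plays no role, even in
$m$-subgeneral position.
Part (a) of his conjecture predicts in particular that
\begin{equation}
\label{conj}
(l-m)\dim W\leqq m .
\end{equation}
Part (b) states that $X\setminus\bigcup D_i$ is complete hyperbolic and
hyperbolically imbedded when $l>2m$.

Our main result is (\ref{conj}) in the range $l>2m$, where it asserts that
there is no curve (\ref{curve}) at all.

\begin{theorem}
\label{main}
Let $\{D_i\}_{i=1}^l$ be ample divisors in $m$-subgeneral position on a
projective variety $X$.
Assume that a subvariety $W\subset X$ admits a non-constant holomorphic curve
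{\rm (\ref{curve})} with Zariski dense image.
Let $s$ be the number of the $D_i$ which contain $W$.
Then
$$
l\leqq 2m-s .
$$
\end{theorem}

\begin{corollary}
\label{cor}
Let $X$ and $\{D_i\}_{i=1}^l$ be as above, and assume that $l\geqq 2m+1$.
\begin{enumerate}
\item
If $f:\C\to X$ is holomorphic and every $D_i$ either contains or misses
$f(\C)$, then $f$ is constant.
\item
The space $X\setminus\bigcup_{i=1}^lD_i$ is complete hyperbolic and
hyperbolically imbedded into $X$.
\end{enumerate}
In particular, these statements hold for any $2\dim X+1$ ample divisors in
general position.
\end{corollary}

The number $2m+1$ cannot be lowered (Remark \ref{rem}, (i)).
Levin [L09] proved (ii) for $l>2m\dim X$, and for five ample divisors in
general position on a surface.
An estimate of Autissier [A09] improves the first bound to $l\geqq 2m\dim X$
when $\dim X\geqq2$; see [HL20] and [JL22].
In general position this is $l\geqq2m^2$.
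Those two papers also quote from [NW14] the bound $l\geqq 2m+\varrho$ for
general position; we comment on it in Remark \ref{rem}, (ii).
For $2m$ ample divisors in general position on a Cohen-Macaulay variety of
dimension $m\geqq2$, Autissier [A11] proved that an entire curve in the
complement is not Zariski dense.

Theorem \ref{main} follows from a Second Main Theorem which requires no
non-degeneracy of the curve (the notation is recalled in \S3).

\begin{theorem}
\label{smt}
Let $\{D_i\}_{i=1}^l$ be divisors in $m$-subgeneral position on a projective
variety $X$.
Let $A$ be an ample $\Q$-divisor, and let $c_i$ be positive rational numbers
such that every $c_iD_i-A$ is nef.
Let $f:\C\to X$ be a non-constant holomorphic curve which is not contained in
any $D_i$.
Then
$$
(l-2m)\,T_f(r,A)\leqq\sum_{i=1}^l c_iN_f(r,D_i)+o(T_f(r,A))
$$
as $r\to\infty$ outside a set of finite logarithmic measure.
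\end{theorem}

Such $A$ and $c_i$ exist whenever the $D_i$ are ample.
The case where all $c_iD_i$ are linearly equivalent to $A$ is the theorem of
Eremenko and Sodin ([ES92], [E02, Theorem 7]).
The Second Main Theorem of Heier and Levin [HL21] also allows different
classes, but under the opposite condition that $A-c_iD_i$ be nef, and for
Zariski dense curves.

The proof builds on the potential theoretic method of [ES92].
That method compares the functions $-\log\|\sigma_i\circ f\|$, where
$\sigma_i$ is a section defining $D_i$.
It uses the fact that they all have the same Riesz measure when the divisors
are omitted.
For divisors in different classes these measures are different.
We rescale a second time, at a point where their densities are approximately
constant, and this makes them proportional.
Rescaling at such a point is a known device in two-phase problems for harmonic
measure; see Kenig-Preiss-Toro [KPT09] and Tolsa-Volberg [TV18].

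We do not prove (\ref{conj}) in the range $m<l\leqq2m$, nor the analogue of
Corollary \ref{cor} for integral points.
The next two results concern that range.
The first shows that (\ref{conj}), unlike Theorem \ref{main}, includes a
degeneracy theorem for complements of two plane curves, already for $l=2m-2$.

\begin{proposition}
\label{pencil}
Let $C_0$ and $C_\infty$ be plane curves of degree $d\geqq3$ which meet in
$d^2$ distinct points, and assume that every member of their pencil is
irreducible.
Put $m=d^2+1$.
Suppose that {\rm (\ref{conj})} holds for $l=2m-2$ ample hypersurfaces in
general position on every projective manifold of dimension $m$.
Then no entire curve in $\Pj^2(\C)\setminus(C_0\cup C_\infty)$ is Zariski
dense.
\end{proposition}

For smooth $C_0$ and $C_\infty$ the conclusion is a case of the logarithmic
Green-Griffiths conjecture.
It is known for general pairs (see [HWX26] and the references there), but we
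know of no proof which covers all the pairs above.

Levin also conjectured that $l>m+m/\dim X$ excludes Zariski dense entire
curves and Zariski dense integral point sets when the $D_i$ are merely big
(Conjectures 5.1A,B and 5.3A,B in the arXiv version of [L09]).
This is false.

\begin{proposition}
\label{big}
For every $m\geqq2$ there is a smooth rational surface over $\Q$ carrying
$l=2m-2$ nef and big divisors in $m$-subgeneral position, whose complement
contains a Zariski dense entire curve and a Zariski dense $S$-integral point
set for some finite set $S$ of places of $\Q$.
For $m\geqq5$ we have $l>m+m/2$.
\end{proposition}

\section{Riesz charges of non-negative functions.}

We write $B(a,r)$ for an open disk in $\C$, and $B_r=B(0,r)$.
The Laplacian is normalized so that $\Delta\log|z|$ is the unit mass at $0$.
A locally integrable function $u$ is {\it $\delta$-subharmonic} if $\Delta u$
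is a signed Radon measure.
The abbreviation ``a.e.''\ refers to area unless another measure is named, and
functions which agree a.e.\ are identified.
Weak convergence of measures is tested on continuous functions with compact
support.

We begin with a standard compactness statement.

\begin{lemma}
\label{compact}
Let $u_k\geqq0$ be $\delta$-subharmonic on $B_2$, with $|\Delta u_k|(B_2)$
bounded.
Then some subsequence has one of the following properties:
\begin{enumerate}
\item
$u_k\to+\infty$ a.e.;
\item
$u_k$ converges a.e.\ and in $L^1_{\rm loc}(B_2)$ to a $\delta$-subharmonic
function $u$, and $\Delta u_k\to\Delta u$ weakly.
\end{enumerate}
\end{lemma}

{\it Proof.}
Put $p_k(z)=\int_{B_2}\log|z-w|\,d(\Delta u_k)(w)$.
The map $w\mapsto\log|\cdot-w|$ is continuous from $\overline{B_2}$ to
$L^1(B_2)$.
The closed absolutely convex hull of its image is therefore compact, and a
fixed multiple of this hull contains all the $p_k$.
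So we may assume that $p_k$ converges in $L^1(B_2)$ and a.e.

The function $h_k=u_k-p_k$ is harmonic, and $h_k\geqq-|p_k|$.
By the mean value property, the $h_k$ are uniformly bounded from below on
compact subsets of $B_2$.
By Harnack's theorem, a subsequence converges locally uniformly, either to
$+\infty$ or to a harmonic function.
These two cases give (i) and (ii).
{\it Q.E.D.}

\medskip
The following lemma is the uniqueness argument of Eremenko and Sodin
(cf.\ [E02, \S3]).

\begin{lemma}
\label{equal}
Let $\nu$ be a positive Radon measure on $B_2$, and let $m\geqq0$.
Let $w_1,\ldots,w_{2m+1}$ be non-negative functions on $B_2$, each of which is
either identically $+\infty$ or $\delta$-subharmonic with $\Delta w_i=\nu$.
If at most $m$ of them are non-zero at a.e.\ point, then $\nu=0$.
\end{lemma}

{\it Proof.}
At a.e.\ point at least $m+1$ of the functions vanish.
Hence there is a set $J$ of $m+1$ indices such that the $w_j$, $j\in J$,
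vanish simultaneously on a set of positive area.
None of these is identically $+\infty$.
Their differences are harmonic and vanish on a set of positive area, so they
all coincide with one function $w$.
Since $m+1$ of the functions can be simultaneously non-zero only on a null
set, $w=0$ a.e.
Thus $\nu=\Delta w=0$.
{\it Q.E.D.}

\medskip
We now drop the assumption that the Riesz charges are equal.
For $m=1$ the next theorem is in essence the fact that the harmonic measures
of three disjoint plane domains have no common part
(Bishop [B91], Eremenko-Fuglede-Sodin [EFS92]).

\begin{theorem}
\label{charge}
Let $u_1,\ldots,u_l$ be non-negative $\delta$-subharmonic functions on a plane
domain, at most $m$ of which are positive at a.e.\ point.
Let $\mu,\zeta_1,\ldots,\zeta_l$ be positive Radon measures such that
$\Delta u_i\geqq\mu-\zeta_i$ for all $i$.
Then
$$
\sum_{i=1}^l\zeta_i\geqq(l-2m)\,\mu .
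$$
\end{theorem}

{\it Proof.}
Let $g_i$ and $e_i$ be the densities, with respect to $\mu$, of the absolutely
continuous parts of $\Delta u_i$ and $\zeta_i$.
Then $e_i\geqq0$ and $e_i\geqq1-g_i$ hold $\mu$-a.e.
It suffices to prove that
\begin{equation}
\label{count}
\#\{i:\ g_i(a)>0\}\leqq2m\qquad\hbox{for $\mu$-a.e.\ }a .
\end{equation}
Indeed, (\ref{count}) gives $\sum e_i\geqq l-2m$ at $\mu$-a.e.\ point, and
$\zeta_i\geqq e_i\mu$.

We use the Lebesgue-Besicovitch differentiation theorem ([M95, Chapter 2]).
It shows that $\mu$-a.e.\ point $a$ lies in the support of $\mu$ and satisfies
\begin{gather}
\label{dens1}
\lim_{r\to0}\frac{|\Delta u_i-g_i(a)\mu|(B(a,r))}{\mu(B(a,r))}=0,
\qquad 1\leqq i\leqq l,\\
\label{dens2}
\limsup_{r\to0}\frac{r^2}{\mu(B(a,r))}<\infty .
\end{gather}
Here (\ref{dens1}) holds at the Lebesgue points of $g_i$ at which the singular
part of $\Delta u_i$ has density zero.
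Property (\ref{dens2}) says that area has a finite derivative with respect to
$\mu$.

Fix such a point $a$.
There are radii $r_k\to0$ with
\begin{equation}
\label{doubling}
\mu(B(a,2r_k))\leqq8\,\mu(B(a,r_k)) .
\end{equation}
For otherwise $\mu(B(a,2^{-j}r))=O(8^{-j})$ for a small fixed $r$, contrary to
(\ref{dens2}).

Suppose that (\ref{count}) fails at $a$; say $g_i(a)>0$ for
$1\leqq i\leqq2m+1$.
Put $M_k=\mu(B(a,r_k))$, and define measures and functions on $B_2$ by
$$
\nu_k(E)=\frac{\mu(a+r_kE)}{M_k},\qquad
w_{ik}(z)=\frac{u_i(a+r_kz)}{g_i(a)M_k},\quad 1\leqq i\leqq2m+1 .
$$
We have $\nu_k(B_1)=1$, and $\nu_k(B_2)\leqq8$ by (\ref{doubling}).
Riesz charges in the plane are invariant under dilations, so (\ref{dens1}) and
(\ref{doubling}) give
$$
|\Delta w_{ik}-\nu_k|(B_2)\to0 .
$$
Passing to a subsequence, we may assume that $\nu_k\to\nu$ weakly on $B_2$.
Then $\nu(\overline{B_1})\geqq1$.
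By Lemma \ref{compact} we may also assume that $w_{ik}\to w_i$ a.e., where
either $w_i\equiv+\infty$ or $\Delta w_i=\nu$.

For a.e.\ $z$ and all $k$, at most $m$ of the numbers $w_{ik}(z)$ are
positive.
Hence at most $m$ of their limits are non-zero.
Lemma \ref{equal} now gives $\nu=0$, a contradiction.
{\it Q.E.D.}

\medskip
In the application the functions are only bounded, and not zero, off $m$ of
the indices.
A compactness argument gives the required form of Theorem \ref{charge}.

\begin{lemma}
\label{global}
Let $l>2m$ and $c\geqq0$.
Let $u_1,\ldots,u_l$ be non-negative $\delta$-subharmonic functions on $\C$,
at most $m$ of which exceed $c$ at a.e.\ point.
Assume that $\Delta u_i=\mu_i-\zeta_i$, where $\mu_i,\zeta_i,\mu$ are positive
Radon measures with $\mu_i\geqq\mu$.
Put
$$
\zeta=\sum_{i=1}^l\zeta_i,\qquad \tau=\sum_{i=1}^l(\mu_i+\zeta_i).
$$
Then for $0<\epsilon<1$ there is a constant $C=C(l,m,c,\epsilon)$ such that
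$$
(l-2m)\,\mu(B_t)\leqq\zeta(B_{(1+3\delta)t})
+7\epsilon\,\tau(B_{(1+3\delta)t})+4C\delta^{-2}
$$
for all $t>0$ and $0<\delta\leqq1$.
\end{lemma}

{\it Proof.}
We first find $C$ such that, for all data as in the lemma and every disk,
\begin{equation}
\label{local}
(l-2m)\,\mu(B(a,\rho))\leqq\zeta(B(a,(1+\epsilon)\rho))
+\epsilon\,\tau(B(a,2\rho))+C .
\end{equation}
By an affine change of variable it is enough to treat $a=0$, $\rho=1$.
If there is no such $C$, then for every $k$ there are data, marked by a
superscript $k$, with
\begin{equation}
\label{violate}
(l-2m)\,\mu^k(B_1)>\zeta^k(B_{1+\epsilon})+\epsilon M_k+k,
\qquad M_k:=\tau^k(B_2).
\end{equation}
Since $M_k\geqq l\,\mu^k(B_1)$, we have $M_k\to\infty$.

Divide the $k$-th functions and measures by $M_k$.
After passing to a subsequence, the measures converge weakly on $B_2$ to limits
$\mu^\infty,\mu_i^\infty,\zeta_i^\infty$; put
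$\zeta^\infty=\sum\zeta_i^\infty$.
By Lemma \ref{compact} we may assume that the functions converge a.e.\ to
limits $u_i^\infty$.
Since $c/M_k\to0$, at most $m$ of these limits are non-zero at a.e.\ point.

Let $s$ be the number of the $u_i^\infty$ which are identically $+\infty$, so
that $s\leqq m$.
The other $l-s$ limits satisfy
$\Delta u_i^\infty\geqq\mu^\infty-\zeta_i^\infty$, and at most $m-s$ of them
are positive at a.e.\ point.
Theorem \ref{charge} yields
$$
\zeta^\infty\geqq\bigl(l-s-2(m-s)\bigr)\mu^\infty\geqq(l-2m)\,\mu^\infty .
$$
On the other hand, (\ref{violate}) and weak convergence give
$$
(l-2m)\,\mu^\infty(\overline{B_1})\geqq\zeta^\infty(B_{1+\epsilon})+\epsilon
\geqq\zeta^\infty(\overline{B_1})+\epsilon .
$$
This contradiction proves (\ref{local}).

Now put $\rho=\delta t$, integrate (\ref{local}) over $a\in B_{t+\rho}$ with
respect to area, and divide by $\pi\rho^2$.
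By Fubini's theorem,
$$
(l-2m)\,\mu(B_t)\leqq(1+\epsilon)^2\zeta(B_{t+3\rho})
+4\epsilon\,\tau(B_{t+3\rho})+C(1+\delta^{-1})^2 .
$$
The lemma follows, because $(1+\epsilon)^2\leqq1+3\epsilon$ and
$\zeta\leqq\tau$.
{\it Q.E.D.}

\section{Ample divisors and order functions.}

Let $L$ be an ample $\Q$-line bundle on $X$.
A {\it Fubini-Study metric} on $L$ is the $k$-th root of the metric induced by
a projective imbedding given by a multiple $kL$.
We use only metrics which are products of rational powers of such metrics, so
the singularities of $X$ cause no difficulty.

Let $f:\C\to X$ be a non-constant holomorphic curve, and let $\mu_L$ be the
curvature of $f^*L$, regarded as a measure on $\C$.
It has a smooth density.
For a Fubini-Study metric it is a positive measure which charges every disk.
Let $D$ be a divisor not containing $f(\C)$, and let $\sigma$ be a section of
$\mathcal{O}(D)$ which defines it.
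Let $\zeta_D$ count the zeros of $\sigma\circ f$ with multiplicity.
The Poincar\'e-Lelong formula reads
\begin{equation}
\label{PL}
\Delta\bigl(-\log\|\sigma\circ f\|\bigr)=\mu_D-\zeta_D .
\end{equation}
The order function and the counting function are
$$
T_f(r,L)=\int_1^r\mu_L(B_t)\frac{dt}{t},\qquad
N_f(r,D)=\int_1^r\zeta_D(B_t)\frac{dt}{t}.
$$
We need the following standard facts (cf.\ [NO90]).
A change of metric changes $T_f(r,L)$ by $O(1)$.
If $A$ and $bA-D$ are ample, then
\begin{equation}
\label{FMT}
N_f(r,D)\leqq T_f(r,D)+O(1)\leqq b\,T_f(r,A)+O(1).
\end{equation}
If $A$ is ample and $\mu_A(\C)<\infty$, then $f$ extends to a morphism
$\Pj^1(\C)\to X$, and $\mu_A(\C)=\deg f^*A$.

The next lemma is not needed for Theorems \ref{main} and \ref{smt}.
It shows that on smooth varieties subgeneral position can always be obtained
by restricting divisors in general position.

\begin{lemma}
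\label{lift}
Let $W$ be a projective manifold of dimension $n\geqq1$, and let
$\{D_i\}_{i=1}^l$ be ample divisors of $W$ in $m$-subgeneral position, with
$l>m>n$.
Put $M=W\times\Pj^{m-n}$ and $e=(1:0:\cdots:0)$.
Then there are reduced ample divisors $D_i'$ in general position on $M$ such
that
$$
D_i'\cap(W\times\{e\})=D_i\times\{e\}
$$
as sets.
If $W$ and the $D_i$ are defined over a number field, the $D_i'$ can be taken
over the same field.
\end{lemma}

{\it Proof.}
Replacing the $D_i$ by multiples, we may assume that they are very ample.
Let $\sigma_i$ define $D_i$, and let $y_0,\ldots,y_{m-n}$ be the homogeneous
coordinates of $\Pj^{m-n}$.
Define $D_i'$ by
$$
\sigma_iy_0+\sum_{j=1}^{m-n}\sigma_{ij}y_j=0,
$$
where the $\sigma_{ij}\in H^0(W,\mathcal{O}(D_i))$ are general.
They can be chosen over the field of definition, since this field is infinite.
The divisor $D_i'$ is ample and has the required intersection with
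$W\times\{e\}$.
It is a general member of a linear system whose base locus $D_i\times\{e\}$
has codimension at least two.
By Bertini's theorem it is reduced, and off $W\times\{e\}$ any $k$ of the
$D_i'$ meet in codimension at least $k$.

It remains to bound the dimension $d$ of a component $Z$ of the intersection
of $k$ of the $D_i$.
By ampleness, $Z$ meets the intersection of any $\min\{d,l-k\}$ of the other
$D_i$.
Hence $k+\min\{d,l-k\}\leqq m<l$.
This forces $d\leqq m-k=\dim M-k$.
{\it Q.E.D.}

\section{Proofs.}

{\it (a) Proof of Theorem \ref{smt}.}

We may assume that $l>2m$.
Choose an integer $k>0$ such that all $kc_i$ are integers, and replace $D_i$
by $kc_iD_i$ and $A$ by $kA$.
This reduces the theorem to the case $c_i=1$.
Fix a Fubini-Study metric on $A$ and write
$$
n(r)=\mu_A(B_r),\qquad T(r)=T_f(r,A),\qquad N(r)=\sum_{i=1}^lN_f(r,D_i).
$$

Suppose first that $n(r)$ is bounded.
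Then $f$ extends to $\Pj^1(\C)$, and $T(r)=(d+o(1))\log r$ with
$d=\deg f^*A>0$.
At least $l-m$ of the $D_i$ do not contain $f(\infty)$.
For each of them $\zeta_{D_i}(\C)=\deg f^*D_i\geqq d$, because $D_i-A$ is nef.
Hence $N(r)\geqq(l-m-o(1))T(r)$, which implies the assertion.

From now on let $n(r)\to\infty$.
We first choose the exceptional set.
Put $x=\log r$ and $S(x)=T(e^x)/x$.
Since $S(x)$ is the mean of $n(e^y)$ over $0\leqq y\leqq x$, it is a positive
non-decreasing $C^1$ function which tends to $\infty$.
Moreover,
$$
\frac{S'(x)}{S(x)}=\frac{n(r)}{T(r)}-\frac1x,\qquad
\int_1^\infty\frac{S'(x)}{S(x)^{5/4}}\,dx<\infty .
$$
Therefore the set $E$ of those $r\geqq e$ for which $S'>S^{5/4}$ has finite
logarithmic measure.
For $r\geqq e$ outside $E$ we have $n(r)\leqq(1+S^{1/4})T(r)$.
Put $\delta=\delta(r)=S^{-1/3}$.
As $r\to\infty$ outside $E$, we have $\delta\to0$ and
\begin{equation}
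\label{growth}
\begin{split}
T(r)-T\Bigl(\frac{r}{1+3\delta}\Bigr)&\leqq3\delta\,n(r)=o(T(r)),\\
\delta^{-2}\log r&=S^{-1/3}\,T(r)=o(T(r)).
\end{split}
\end{equation}

Fix a rational number $\epsilon$ with $0<\epsilon<1$.
The $\Q$-divisor
$$
D_i-(1-\epsilon)A=(D_i-A)+\epsilon A
$$
is ample.
Multiplying a Fubini-Study metric on it by the $(1-\epsilon)$-th power of the
metric on $A$, we obtain a metric on $\mathcal{O}(D_i)$ for which
$$
\mu_{D_i}\geqq(1-\epsilon)\mu_A .
$$
Take a section $\sigma_i$ defining $D_i$, with $\|\sigma_i\|\leqq1$ on $X$,
and put
$$
u_i=-\log\|\sigma_i\circ f\|\geqq0 .
$$
For every set $J$ of $m+1$ indices, the continuous function
$\max_{j\in J}\|\sigma_j\|$ has no zero on the compact space $X$.
So there is a constant $c$ such that at most $m$ of the $u_i$ exceed $c$ at
any point of $\C$.
In view of (\ref{PL}), Lemma \ref{global} applies with
$$
\mu_i=\mu_{D_i},\qquad \zeta_i=\zeta_{D_i},\qquad \mu=(1-\epsilon)\mu_A .
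$$

Let $r$ be large, keep $\delta=\delta(r)$ fixed, and integrate the inequality
of that lemma against $dt/t$ from $1$ to $r/(1+3\delta)$.
We get
\begin{multline*}
(l-2m)(1-\epsilon)\,T\Bigl(\frac{r}{1+3\delta}\Bigr)\\
\leqq N(r)+7\epsilon\Bigl(\sum_{i=1}^lT_f(r,D_i)+N(r)\Bigr)
+4C\delta^{-2}\log r .
\end{multline*}
Choose $b$, independently of $\epsilon$, such that all $bA-D_i$ are ample.
By (\ref{FMT}), the expression in the large parentheses on the right is at
most $2lb\,T(r)+O(1)$.
Together with (\ref{growth}) this gives
$$
\liminf_{r\to\infty,\ r\notin E}\frac{N(r)}{T(r)}
\geqq(l-2m)(1-\epsilon)-14\,lb\,\epsilon .
$$
Neither $E$ nor $b$ depends on $\epsilon$.
Letting $\epsilon\to0$ completes the proof.

\medskip
{\it (b) Proofs of Theorem \ref{main} and Corollary \ref{cor}.}

We have $s\leqq m$.
The $l-s$ divisors which do not contain $W$ restrict to ample divisors of $W$
in $(m-s)$-subgeneral position, and $f$ omits all of them.
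Let $A$ be so small a positive rational multiple of an ample divisor of $W$
that all the differences $D_i|_W-A$ are ample.
Theorem \ref{smt}, applied on $W$, gives
$$
\bigl(l-s-2(m-s)\bigr)\,T_f(r,A)\leqq o(T_f(r,A))
$$
along a sequence $r\to\infty$.
Hence $l\leqq2m-s$, and Theorem \ref{main} is proved.

Corollary \ref{cor}, (i) follows by taking for $W$ the Zariski closure of
$f(\C)$.
For (ii) we use Green's criterion ([G77], [Ko98, Theorem 3.6.13]), as in
[NW02].

\begin{lemma}
\label{green}
Let $D_1,\ldots,D_l$ be Cartier divisors on a compact complex space $X$.
Suppose that none of the strata
$$
\Bigl(X\cap\bigcap_{i\in J}D_i\Bigr)\setminus\bigcup_{i\notin J}D_i,
\qquad J\subset\{1,\ldots,l\},
$$
contains a non-constant entire curve.
Then $X\setminus\bigcup D_i$ is complete hyperbolic and hyperbolically
imbedded into $X$.
\end{lemma}

The hypothesis of this lemma is exactly (i), so (ii) follows.

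\medskip
{\it (c) Proof of Proposition \ref{pencil}.}

Let $W$ be the blow-up of $\Pj^2(\C)$ at the $d^2$ base points, with
exceptional curves $E_1,\ldots,E_{d^2}$.
The pencil defines a morphism $W\to\Pj^1(\C)$.
Its fibers are the strict transforms of the members of the pencil, and hence
are irreducible.
The $E_j$ are disjoint sections.
Let $\Phi_0$ and $\Phi_\infty$ be the fibers which correspond to $C_0$ and
$C_\infty$, and consider the $l=2d^2$ divisors
$$
2\Phi_0+E_j,\qquad 2\Phi_\infty+E_j,\qquad 1\leqq j\leqq d^2 .
$$
Each of them has self-intersection $3$, degree $1$ on $E_j$, and degree $1$ on
a fiber.
It has positive degree on every other irreducible curve, because such a curve
meets the fibers.
By the Nakai-Moishezon criterion it is ample.

A point of $W$ lies on at most one of $\Phi_0,\Phi_\infty$ and on at most one
$E_j$.
Hence it lies on at most $d^2+1=m$ of these divisors, and $l=2m-2$.
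By Lemma \ref{lift}, they are cut out on $W$ by ample hypersurfaces in general
position on an $m$-dimensional projective manifold.

A Zariski dense entire curve in $\Pj^2(\C)\setminus(C_0\cup C_\infty)$ would
lift to a Zariski dense curve in $W$ omitting all these hypersurfaces.
Then (\ref{conj}) would give $2(m-2)\leqq m$, which is impossible since
$m\geqq10$.

\medskip
{\it (d) Proof of Proposition \ref{big}.}

The construction uses the relation between integral points on blow-ups and
divisibility, which was studied by Corvaja and Zannier [CZ10].
Put $k=m-1$.
Let $(t,x)$ be the coordinates of $\Pj^1\times\Pj^1$, and let $X$ be its
blow-up at the points $(j,1)$, $1\leqq j\leqq k$.
Let $H_0$, $H_\infty$ and $F_j$ be the strict transforms of $\{x=0\}$,
$\{x=\infty\}$ and $\{t=j\}$.
Consider the $l=2k$ divisors
$$
H_0+F_j,\qquad H_\infty+F_j,\qquad 1\leqq j\leqq k .
$$
For $H=H_0$ or $H_\infty$ we have $H^2=0$, $H\cdot F_j=1$ and $F_j^2=-1$.
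So $H+F_j$ has non-negative degree on both of its components, and its
self-intersection is $1$.
It is therefore nef and big.
Since $H_0\cap H_\infty=\emptyset$ and the $F_j$ are disjoint, no point lies
on more than $k+1=m$ of the divisors.

Put $P(t)=\prod_{j=1}^k(t-j)$.
The curve $z\mapsto(z,e^{P(z)})$ is Zariski dense, because $e^{P}$ is
transcendental.
It omits $\{x=0\}$ and $\{x=\infty\}$.
It meets $\{t=j\}$ only at the center $(j,1)$, and it does so transversally.
Hence its lift to $X$ omits $H_0$, $H_\infty$ and all $F_j$.

For integral points, let $S$ consist of the infinite place and the primes
dividing $2\cdot k!$.
Carry out the same blow-up over the ring of $S$-integers, where the $k$ centers
are disjoint sections.
Take an integer $t>k$ and $x=2^N$, where $N$ is a positive multiple of the
order of $2$ modulo the odd part of $P(t)$.

Let $p\notin S$ be a prime.
The reduction modulo $p$ of the point $(t,x)\in X(\Q)$ is not on
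$H_0\cup H_\infty$, since $x$ is an $S$-unit.
It is on $F_j$ if and only if $v_p(t-j)>v_p(x-1)$.
This does not happen, because the odd part of $P(t)$ divides $x-1$.
So these points form an $S$-integral point set.
They are Zariski dense, as each of infinitely many values of $t$ occurs with
infinitely many values of $x$.

\begin{remark}
\label{rem}{\rm
(i) Theorem \ref{main} and Corollary \ref{cor} are optimal for every $m$, by a
classical example.
Take $2m$ hyperplanes in general position in $\Pj^m(\C)$.
The first $m$ of them meet in one point, and the last $m$ in another.
The line through these two points meets the hyperplanes nowhere else, so the
complement contains $\C^*$.
Adding further general hyperplanes and taking the curve $e^z$ in this line
shows that the coefficient $l-2m$ in Theorem \ref{smt} is also optimal.

(ii) In [HL20] and [JL22], Theorems 7.3.4 and 9.7.6 of [NW14] are quoted as
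giving hyperbolicity, and finiteness of integral point sets, for
$l\geqq2m+\varrho$ ample divisors in general position.
Lemma \ref{lift} shows that a criterion of this shape is stronger than it
appears.
Let $W$ be smooth, with $l\geqq2m+1$ ample divisors in $m$-subgeneral
position, and repeat each divisor $K$ times.
The lemma produces $Kl\geqq2Km+K$ ample divisors in general position on a
manifold of dimension $Km$, and the rank of their classes is at most
$\mathrm{rank}\,\mathrm{NS}(W)+1$.
For large $K$ the criterion applies to them.

Thus the statements as quoted, combined with Lemma \ref{lift}, would give
Corollary \ref{cor} for smooth $X$.
They would also give its arithmetic counterpart, which is listed as a
conjecture in [HL20].
We have seen them only in quotation.
Moreover, the reduction leads to a situation in which the method of [NW02]
gives no information: if the $D_i$ are prime and numerically independent and
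$q(W)=0$, then $W\setminus\bigcup D_i$ has no non-zero logarithmic 1-form.
We have therefore not used these statements, and we do not claim the
arithmetic result.

(iii) Theorem \ref{main} settles (\ref{conj}) for $l\geqq2m+1$, and
Proposition \ref{pencil} exhibits a difficulty at $l=2m-2$.
It would be interesting to decide the two cases in between.
For $l=2m$ the question is whether the curve (\ref{curve}) always lies in an
algebraic curve.}
\end{remark}

\section*{\centerline{\normalsize\it References}}

{\small
\begin{itemize}
\setlength{\itemsep}{-3pt}
\item[{[A09]}]
P. Autissier,
G\'eom\'etrie, points entiers et courbes enti\`eres,
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ {\bf 42} (2009), 221-239.
\item[{[A11]}]
P. Autissier,
Sur la non-densit\'e des points entiers,
Duke Math.\ J. {\bf 158} (2011), 13-27.
\item[{[B91]}]
C.J. Bishop,
A characterization of Poissonian domains,
Ark.\ Mat.\ {\bf 29} (1991), 1-24.
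\item[{[CZ10]}]
P. Corvaja and U. Zannier,
Integral points, divisibility between values and entire curves on surfaces,
Adv.\ Math.\ {\bf 225} (2010), 1095-1118.
\item[{[E02]}]
A. Eremenko,
Value distribution and potential theory,
Proc.\ Internat.\ Congress Math., Beijing, 2002, Vol.\ II, 681-690;
arXiv:math/0304332.
\item[{[EFS92]}]
A. Eremenko, B. Fuglede and M. Sodin,
On the Riesz charge of the lower envelope of $\delta$-subharmonic functions,
Potential Anal.\ {\bf 1} (1992), 191-204.
\item[{[ES92]}]
A. Eremenko and M. Sodin,
The value distribution of meromorphic functions and meromorphic curves from
the point of view of potential theory,
St.\ Petersburg Math.\ J. {\bf 3} (1992), 109-136.
\item[{[Fu72]}]
H. Fujimoto,
Extensions of the big Picard's theorem,
T\^ohoku Math.\ J. {\bf 24} (1972), 415-422.
\item[{[G72]}]
M. Green,
Holomorphic maps into complex projective space omitting hyperplanes,
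Trans.\ Amer.\ Math.\ Soc.\ {\bf 169} (1972), 89-103.
\item[{[G77]}]
M. Green,
The hyperbolicity of the complement of $2n+1$ hyperplanes in general position
in $\Pj_n$, and related results,
Proc.\ Amer.\ Math.\ Soc.\ {\bf 66} (1977), 109-113.
\item[{[HL20]}]
G. Heier and A. Levin,
On the degeneracy of integral points and entire curves in the complement of
nef effective divisors,
J. Number Theory {\bf 217} (2020), 301-319; arXiv:1907.00896.
\item[{[HL21]}]
G. Heier and A. Levin,
A generalized Schmidt subspace theorem for closed subschemes,
Amer.\ J. Math.\ {\bf 143} (2021), 213-226.
\item[{[HWX26]}]
L. Hou, P. Wang and S.-Y. Xie,
Invariant two-jets and effective hyperbolicity for complements of two plane
curves,
preprint, 2026, arXiv:2608.22714.
\item[{[JL22]}]
A. Javanpeykar and A. Levin,
Urata's theorem in the logarithmic case and applications to integral points,
Bull.\ London Math.\ Soc.\ {\bf 54} (2022); arXiv:2002.11709.
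\item[{[KPT09]}]
C. Kenig, D. Preiss and T. Toro,
Boundary structure and size in terms of interior and exterior harmonic
measures in higher dimensions,
J. Amer.\ Math.\ Soc.\ {\bf 22} (2009), 771-796.
\item[{[Ko98]}]
S. Kobayashi,
Hyperbolic Complex Spaces,
Grundlehren Math.\ Wiss.\ {\bf 318}, Springer, 1998.
\item[{[L09]}]
A. Levin,
Generalizations of Siegel's and Picard's theorems,
Ann.\ of Math.\ {\bf 170} (2009), 609-655; arXiv:math/0503699.
\item[{[M95]}]
P. Mattila,
Geometry of Sets and Measures in Euclidean Spaces,
Cambridge Univ.\ Press, 1995.
\item[{[NO90]}]
J. Noguchi and T. Ochiai,
Geometric Function Theory in Several Complex Variables,
Transl.\ Math.\ Monogr.\ {\bf 80}, Amer.\ Math.\ Soc., 1990.
\item[{[NW02]}]
J. Noguchi and J. Winkelmann,
Holomorphic curves and integral points off divisors,
Math.\ Z. {\bf 239} (2002), 593-610; arXiv:math/9902014.
\item[{[NW14]}]
J. Noguchi and J. Winkelmann,
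Nevanlinna Theory in Several Complex Variables and Diophantine Approximation,
Grundlehren Math.\ Wiss.\ {\bf 350}, Springer, 2014.
\item[{[TV18]}]
X. Tolsa and A. Volberg,
On Tsirelson's theorem about triple points for harmonic measure,
Int.\ Math.\ Res.\ Not.\ (2018), 3671-3683.
\end{itemize}
}

\end{document}
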